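\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\,\mathrm d}
\newcommand{\m}{\mathsf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}_S}

\title[The maximum of the 2D Coulomb gas potential]{Tightness of the Maximum of the 2D Coulomb Gas Potential at and above the Ginibre Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0<\beta\le2$, place $N$ points on a round sphere with joint density proportional to $\prod_{i<j}|x_i-x_j|^\beta$, and let $X$ be their centered logarithmic potential. We prove that
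\[
 \max X=\frac1{\sqrt\beta}\Bigl(\log N-\frac34\log\log N\Bigr)+O(1),
\]
with an error bounded in $L^1$. The same expansion holds, with $\beta=2$ and a tight error, for the centered logarithm of the characteristic polynomial of a complex Ginibre matrix in the bulk. This establishes the planar form of the Fyodorov--Hiary--Keating prediction up to order one. The proof compares the potential directly with a Gaussian field. A weighted $\bar\partial$ estimate for permutation-invariant observables gives a sub-Gaussian bound with the exact variance, and this bound forces the nonlinear term in the Ward identity to have bounded exponential moments. The Ward identity then drives a Slepian interpolation, whose errors are absorbed by a penalty with a decreasing coefficient.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and main theorems}

Let $S\subset\R^3$ be the sphere of area $N$ centered at the origin, let $R=\sqrt{N/4\pi}$ be its radius, and let $\D x$ be its area measure. The Coulomb gas on $S$ at inverse temperature $\beta>0$ is the probability measure
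\begin{equation}\label{eq:law}
 \D\PP(x_1,\dots,x_N)=\mathsf Z_{N,\beta}^{-1}\prod_{i<j}|x_i-x_j|^\beta\D x_1\cdots\D x_N .
\end{equation}
By rotation invariance its intensity is one. Define the fluctuation measure and the centered potential by
\begin{equation}
 \nu:=\sum_{i=1}^N\delta_{x_i}-\D x,\qquad X(a):=\nu\bigl(\log|a-\cdot|\bigr),\quad a\in S,
\end{equation}
where $\nu(g):=\int g\D\nu$. The potential is unchanged if the sphere and the points are dilated together, so the choice of area is only a convenience. For $\beta=2$, the points are the stereographic images of the eigenvalues of $A^{-1}B$, where $A$ and $B$ are independent complex Gaussian matrices \cite{Kri09}.

Down to the interparticle distance, $X$ resembles a Gaussian field with covariance $\beta^{-1}\log(R/|a-b|)$. The theory of such fields predicts that the maximum of $X$ lies within $O(1)$ of $\beta^{-1/2}\m(N)$, where
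\begin{equation}
 \m(s):=\log s-\tfrac34\log\log s .
\end{equation}
This is the two-dimensional counterpart of the prediction of Fyodorov, Hiary, and Keating for unitary matrices \cite{FHK12}.

\begin{theorem}[Maximum on the sphere]\label{thm:main}
Let $0<\beta\le2$, and let $U$ be a nonempty open subset of the unit sphere, possibly the whole sphere. There are $C$ and $N_0$, depending only on $(\beta,U)$, such that
\begin{equation}
 \E\Bigl|\sup_{a\in RU}X(a)-\frac{\m(N)}{\sqrt\beta}\Bigr|\le C\qquad(N\ge N_0).
\end{equation}
\end{theorem}

We prove a local version, Proposition~\ref{prop:local}, that is uniform in $N$. It passes to the infinite Ginibre process and gives the second main result.

\begin{theorem}[Maximum of the Ginibre characteristic polynomial]\label{thm:ginibre}
Let $G_N$ be an $N\times N$ matrix with independent centered complex Gaussian entries of variance $1/N$, and set
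\begin{equation}
 \Psi_N(z):=\log|\det(G_N-z)|-\frac N2(|z|^2-1).
\end{equation}
For every compact subset $\mathcal K$ of the open unit disk with nonempty interior, the sequence
\begin{equation}
 \max_{z\in\mathcal K}\Psi_N(z)-\frac1{\sqrt2}\Bigl(\log N-\frac34\log\log N\Bigr),\qquad N\ge3,
\end{equation}
is tight.
\end{theorem}

\subsection{The Gaussian comparison theorem}

Fix a smooth nondecreasing $h:[0,\infty)\to[0,1]$ with $h(t)=t^2$ near $0$ and $h=1$ on $[1,\infty)$. For $s>0$ and $u\in\R^3$, define the smoothed logarithm
\begin{equation}
 \ell_s(u):=\log|u|+\int_{|u|}^\infty\bigl(1-h(t/s)\bigr)\frac{\D t}t ,
\end{equation}
and set $X_s(a):=\nu(\ell_s(a-\cdot))$. For $4\le L\le r\le R$ and $a\in S$, put
\begin{equation}
 f_a:=\ell_L(\cdot-a)-\ell_r(\cdot-a),\qquad Z_a:=\nu(f_a)=X_L(a)-X_r(a).
\end{equation}
Thus $Z$ is the part of the potential carried by the scales between $L$ and $r$. Writing $\nabla_S$ for the gradient on $S$, define
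\begin{equation}
 \langle f,g\rangle:=\frac1{2\pi\beta}\int_S\nabla_Sf\cdot\nabla_Sg\D x ,
\end{equation}
and let $(\Gamma_a)$ be a centered Gaussian family with covariance $\langle f_a,f_b\rangle$.

\begin{theorem}[Comparison of free energies]\label{thm:comparison}
Let $0<\beta\le2$ and $\lambda>0$. There are $L_0\ge4$ and $C$, depending only on $(\beta,\lambda)$, such that, whenever $L_0\le L\le r\le R$,
\begin{equation}
 \E\Bigl|\log\sum_{a\in\cA}e^{\lambda Z_a}-c\Bigr|\le\E\Bigl|\log\sum_{a\in\cA}e^{\lambda\Gamma_a}-c\Bigr|+C
\end{equation}
for every nonempty finite set $\cA\subset S$ and every $c\in\R$.
\end{theorem}

Two features are needed for the main theorems. The error does not grow with the cardinality of $\cA$, and the smoothing scale $L$ can be a fixed multiple of the interparticle distance.

\subsection{Proof strategy for the main theorems}

Moving all particles along the gradient of $f_a$ produces a Ward identity
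\[
 \E[(Z_a+A_a)\Phi]=\E[D_a\Phi],
\]
where $D_a$ is the derivative along the flow and $A_a$ is quadratic in $\nu$. If $A_a$ were zero and $D_aZ_b$ were equal to $\langle f_a,f_b\rangle$, this would be Gaussian integration by parts. There are two obstacles.

First, a bound on $A_a$ in absolute value loses a constant at each dyadic scale, hence $\log N$ in total. We obtain the necessary cancellation from the weighted $\bar\partial$ method of Rosenzweig \cite[\S4.1]{Ros26}. On permutation-invariant observables, and for pair exponent at most $2$, the repulsion does not harm H\"ormander's estimate. On the sphere this gives $\log\E e^{\nu(f)}\le\frac12\langle f,f\rangle$, with exactly the Gaussian constant. Since the Ward identity says that $Z_a+A_a$ already accounts for all of this variance, no room is left for $A_a$; see Proposition~\ref{prop:anisotropy}.

Second, the errors in a Slepian interpolation must be evaluated near the random points where the field is largest, and a union bound over these points loses a power of $\log N$. We introduce an envelope $Y_a$ that measures the size of the electric field and of the particle counts around $a$. All error terms, and also the derivative of the envelope itself, are bounded by $CL^{-1/4}(Y_a+Y_b)$; see Proposition~\ref{prop:transport}. We add $\pm\varepsilon Y_a$ to the interpolated field and let $\varepsilon$ decrease to zero along the interpolation. This decrease absorbs every error. At the Gaussian endpoint the envelope is independent of $\Gamma$ and costs only $O(1)$.

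\subsection{Relation to previous work and scope}

For unitary matrices, the first term of the maximum was found by Arguin, Belius, and Bourgade \cite{ABB17} and the second by Paquette and Zeitouni \cite{PZ18}. For circular $\beta$-ensembles, Chhaibi, Madaule, and Najnudel proved tightness \cite{CMN18}, and Paquette and Zeitouni proved convergence in law \cite{PZ25}. These last two works use a recursion with independent coefficients, which has no known planar analogue.

In two dimensions, Rider and Vir\'ag identified the Gaussian free field in the Ginibre potential \cite{RV07}, and Lambert proved that $\max\Psi_N/\log N\to1/\sqrt2$ in probability \cite{Lam20}. This law of large numbers was extended to all $\beta>0$ by Lambert, Lebl\'e, and Zeitouni \cite{LLZ24}, to general confinement by Peilen \cite{Pei24}, and to matrices with independent entries by Cipolloni and Landon \cite{CL25}. For $\beta=2$, Bourgade, Dubach, Hartung, and Keles obtained Fisher--Hartwig asymptotics and convergence to multiplicative chaos \cite{BDHK25}. To our knowledge, neither the $\log\log N$ term nor tightness has been proved before for a two-dimensional Coulomb gas, even at $\beta=2$.

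The symmetric $\bar\partial$ estimate is taken from \cite{Ros26}. At $\beta=2$ it was found independently by Chafa\"i \cite{Cha26} and Suzuki \cite{Suz26}, and we use their multiplication by the Vandermonde determinant. The resulting sub-Gaussian inequality, Proposition~\ref{prop:domination}, is not claimed as new. Inequalities of this kind for $\beta\le2$, and their proof by convexity along geodesics of K\"ahler potentials, are due to Berman \cite{Ber19,Ber24}. We derive the form we need from the $\bar\partial$ estimate. In the same temperature range, Boursier and Lebl\'e recently proved exponential decay of correlations \cite{BL26}; their results are not used here.

Ward identities and their quadratic term, often called the anisotropy, appear in \cite{AHM15,BBNY19,LS18}. Their use as Stein identities for one-dimensional log gases goes back to \cite{LLW19}. Interpolation of a soft maximum, including the case of a random Stein kernel, is developed in \cite{Cha05,NPV14,CCK15}. The Gaussian estimates are those of Ding, Roy, and Zeitouni \cite{DRZ17}. The new steps are Propositions~\ref{prop:transport} and~\ref{prop:anisotropy} and the penalized interpolation proving Theorem~\ref{thm:comparison}.

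We do not prove convergence in law of the recentered maximum. We also do not treat $\beta>2$, or the quadratically confined planar gas when $\beta\ne2$.

\subsection{Organization of the paper}

Section~\ref{sec:model} contains the smoothing estimates and the Ward identity. Section~\ref{sec:dbar} proves the sub-Gaussian inequality. Section~\ref{sec:envelope} estimates the envelope and the anisotropy, and Section~\ref{sec:interpolation} proves Theorem~\ref{thm:comparison}. The main theorems follow in Section~\ref{sec:main}. Section~\ref{sec:outlook} discusses extensions.

\section{Model and Ward identity}\label{sec:model}

From now on $0<\beta\le2$. Constants in $\lesssim$ and $O(\cdot)$ depend only on $\beta$ and on the fixed cutoff functions, unless stated otherwise. The symbol $\nabla$ denotes differentiation in $\R^3$, while $\Delta_S$ and $\dv$ are intrinsic to $S$. The cap $B(z,s):=\{x\in S:|x-z|\le s\}$ has area $\pi s^2$ for $s\le2R$.

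\subsection{Smoothed potentials}

For a function $g$ of $t=|x-a|$,
\begin{equation}\label{eq:radial}
 \Delta_Sg=\frac1t\Bigl(t\Bigl(1-\frac{t^2}{4R^2}\Bigr)g'\Bigr)' .
\end{equation}
Hence $\Delta_S\log|\cdot-a|=2\pi(\delta_a-1/N)$ and $\Delta_SX=2\pi\nu$. Also $\int_SX=0$ by rotation invariance. For smooth $g$,
\begin{equation}\label{eq:field}
 \nu(g)=-\frac1{2\pi}\int_S\nabla_Sg\cdot\nabla_SX\D x .
\end{equation}
The function $\ell_s$ is smooth on $\R^3$. It dominates $\log|u|$ and equals it for $|u|\ge s$. Moreover,
\begin{equation}\label{eq:ell}
 \ell_s(u)=\log(s+|u|)+O(1),\qquad|\nabla^j\ell_s(u)|\le C_j(s+|u|)^{-j}\quad(j\ge1).
\end{equation}

\begin{lemma}[Smoothing and covariance]\label{lem:smoothing}
For $1\le s\le R$, the function $k_s(a,\cdot):=\frac1{2\pi}\Delta_S\ell_s(\cdot-a)+\frac1N$ is a probability density supported in $B(a,s)$, and $k_s\lesssim s^{-2}$. We have
\begin{equation}\label{eq:smoothing}
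 X_s(a)=\int_Sk_s(a,x)X(x)\D x,\qquad X\le X_s+O(s^2),
\end{equation}
and
\begin{equation}\label{eq:cov}
 \beta\langle f_a,f_b\rangle=\log\frac{r+|a-b|}{L+|a-b|}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:radial},
\[
 2\pi k_s=\frac{h'(t/s)}{st}\Bigl(1-\frac{t^2}{4R^2}\Bigr)+\frac{1-h(t/s)}{2R^2},
\]
which gives the assertions on $k_s$. The identity in \eqref{eq:smoothing} follows from \eqref{eq:field} and $\int_SX=0$. Since $\log|\cdot|\le\ell_s$, discarding the particles gives $X(a)-X_s(a)\le\int_S(\ell_s-\log|\cdot|)(a-x)\D x\lesssim s^2$.

Finally, $\beta\langle f_a,f_b\rangle=\int_Sf_a\,(k_r-k_L)(b,\cdot)$ and $f_a(x)=\log\frac{L+|x-a|}{r+|x-a|}+O(1)$. The term with $k_L$ gives the logarithm in \eqref{eq:cov}. The term with $k_r$ is $O(1)$, because $\int_S|f_a|\lesssim r^2$.
\end{proof}

\subsection{Integration by parts along a flow}

Let $v_a:=(2\pi\beta)^{-1}\nabla_Sf_a$. Extend it to the ball $\{|x|\le R\}$ by the formula $(2\pi\beta)^{-1}(I-xx^{\mathsf T}/R^2)\nabla f_a$. Since $L\le r\le R$, \eqref{eq:ell} gives
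\begin{equation}\label{eq:v}
 |\nabla^jv_a(x)|\lesssim(L+|x-a|)^{-1-j}\qquad(0\le j\le2).
\end{equation}
Let $D_a$ denote the right derivative along the flow that moves every particle with velocity $v_a$. Define the bounded symmetric kernel
\[
 K_a(x,y):=\frac{(v_a(x)-v_a(y))\cdot(x-y)}{|x-y|^2},
\]
and set
\begin{equation}
 A_a:=-\nu(\dv v_a)-\frac\beta2\iint_{x\ne y}K_a\D\nu\D\nu,\qquad W_a:=Z_a+A_a .
\end{equation}

\begin{proposition}[Ward identity]\label{prop:ward}
Let $\Phi$ be a bounded function of the collision-free configuration. Suppose that, along the flow lines of $D_a$, it is uniformly Lipschitz and has a right derivative. Then
\begin{equation}\label{eq:ward}
 \E[W_a\Phi]=\E[D_a\Phi].
\end{equation}
\end{proposition}

\begin{proof}
The flow preserves the collision-free configurations. Change variables along it in \eqref{eq:law} and differentiate at time zero. This is justified by dominated convergence, since $K_a$ is bounded. We obtain \eqref{eq:ward} with $W_a$ replaced by
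\begin{equation}\label{eq:W}
 -\sum_i\dv v_a(x_i)-\frac\beta2\sum_{i\ne j}K_a(x_i,x_j).
\end{equation}
The function $x\mapsto\int_S\log|x-y|\D y$ is constant on $S$. Therefore
\begin{equation}\label{eq:Krow}
 \int_SK_a(x,y)\D y=-\int_S\dv v_a(y)\log|x-y|\D y=-\frac1\beta\Bigl(f_a(x)-\frac1N\int_Sf_a\Bigr).
\end{equation}
Substituting $\sum_i\delta_{x_i}=\nu+\D x$ in \eqref{eq:W} and using \eqref{eq:Krow} shows that \eqref{eq:W} equals $Z_a+A_a$.
\end{proof}

\begin{lemma}[Derivative of the anisotropy]\label{lem:DA}
For $a,b\in S$, let $K'(x,y):=(v_a(x)\cdot\nabla_x+v_a(y)\cdot\nabla_y)K_b(x,y)$. Then
\begin{equation}\label{eq:DA}
 D_aA_b=-\sum_i(v_a\cdot\nabla_S\dv v_b)(x_i)-\frac\beta2\iint_{x\ne y}K'\D\nu\D\nu+\beta\int_S\nu(K_b(\cdot,y))\,\dv v_a(y)\D y .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:W}, $D_aW_b$ is the first term of \eqref{eq:DA} minus $\frac\beta2\sum_{i\ne j}K'(x_i,x_j)$. The first derivatives of $K_b$ are bounded by a multiple of $|x-y|^{-1}$, which is integrable. Hence \eqref{eq:Krow} and an integration by parts give $\int_SK'(\cdot,y)\D y=J_1+J_2$, where
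\[
 J_1=-\frac1\beta\,v_a\cdot\nabla_Sf_b,\qquad J_2=-\int_SK_b(\cdot,y)\,\dv v_a(y)\D y .
\]
The symmetry of $K_b$ gives $\int_SJ_1=\int_SJ_2$. Consequently,
\[
 \sum_{i\ne j}K'(x_i,x_j)=\iint_{x\ne y}K'\D\nu\D\nu+2\nu(J_2)+2\sum_iJ_1(x_i).
\]
Since $-\beta\sum_iJ_1(x_i)=D_aZ_b$, subtracting $D_aZ_b$ from $D_aW_b$ leaves \eqref{eq:DA}.
\end{proof}

\section{A sharp sub-Gaussian inequality}\label{sec:dbar}

\subsection{Permutation-invariant functions via weighted \texorpdfstring{$\bar\partial$}{d-bar}}

For a smooth real function $f$ on $S$, let $\E_f$ and $\Var_f$ refer to the probability measure proportional to $e^{\sum_if(x_i)}\PP$. Set
\begin{equation}
 \kappa:=\frac{2\pi\beta(N-1)+8\pi}N\ge2\pi\beta .
\end{equation}

\begin{proposition}[Variance bound under a tilt]\label{prop:dbar}
If $\Delta_Sf<\kappa$ on $S$, then every smooth real permutation-invariant function $F$ satisfies
\begin{equation}\label{eq:dbar}
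 \Var_f(F)\le\E_f\sum_{i=1}^N\frac{|\nabla_{S,i}F|^2}{\kappa-\Delta_Sf(x_i)} .
\end{equation}
\end{proposition}

\begin{proof}
Identify $S$ with the complex projective line. On $S^N$, take the line bundle $\mathcal O(N-1)^{\boxtimes N}$ with its rotation-invariant metric. The Vandermonde determinant $V$ is a holomorphic section, and $|V|^2$ is a constant multiple of $\prod_{i<j}|x_i-x_j|^2$. Every antisymmetric holomorphic section is a constant multiple of $V$, since in affine coordinates it is an antisymmetric polynomial of degree at most $N-1$ in each variable.

For $\epsilon>0$, multiply the metric by $e^{-\psi_\epsilon}$, where
\[
 \psi_\epsilon:=\Bigl(1-\frac\beta2\Bigr)\sum_{i<j}\log(|x_i-x_j|^2+\epsilon)-\sum_if(x_i).
\]
Work in product conformal coordinates that are isometric at the point considered. Off the diagonal, the Levi form of $\log|x-y|^2$ is $-\pi/N$ times the identity. For any real function $w$,
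\[
 i\partial\bar\partial\log(e^w+\epsilon)\ge\frac{e^w}{e^w+\epsilon}\,i\partial\bar\partial w .
\]
So the Levi form of $\log(|x-y|^2+\epsilon)$ is at least $-\pi/N$, on the diagonal as well by continuity. Because $\beta\le2$, the curvature of the weighted bundle plus the Ricci curvature of $S^N$ is at least the diagonal form with entries
\[
 \frac14\Bigl(\frac{4\pi(N-1)}N-(2-\beta)\frac{2\pi(N-1)}N+\frac{8\pi}N-\Delta_Sf(x_i)\Bigr)=\frac{\kappa-\Delta_Sf(x_i)}4>0 .
\]
The H\"ormander--Demailly estimate \cite[Chap.~VIII, \S6]{Dem12}, on the compact manifold $S^N$, gives a solution of $\bar\partial u=(\bar\partial F)V$ with
\[
 \int|u|^2e^{-\psi_\epsilon}\le\int\sum_i\frac{4|\bar\partial_iF|^2}{\kappa-\Delta_Sf(x_i)}\,|V|^2e^{-\psi_\epsilon}.
\]
Antisymmetrizing $u$ preserves the equation and does not increase its norm. Then $FV-u$ is holomorphic and antisymmetric, so $u=(F-c)V$ for a constant $c$. For real $F$ we have $4|\bar\partial_iF|^2=|\nabla_{S,i}F|^2$. This proves \eqref{eq:dbar} for the measure proportional to $|V|^2e^{-\psi_\epsilon}$. Let $\epsilon\downarrow0$.
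\end{proof}

\subsection{Integration along a geodesic}

The following argument follows Berman \cite{Ber19,Ber24}.

\begin{proposition}[Gaussian domination]\label{prop:domination}
For every smooth real function $f$ on $S$,
\begin{equation}\label{eq:domination}
 \log\E e^{\nu(f)}\le\tfrac12\langle f,f\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Set $\Lambda(f):=\log\E e^{\sum_if(x_i)}$ and $\mathcal E(f):=\kappa\int_Sf+\frac12\int_S|\nabla_Sf|^2$. Since $\kappa\ge2\pi\beta$, it suffices to prove $\kappa\Lambda(f)\le\mathcal E(f)$.

Suppose first that $\Delta_Sf<\kappa$. For every $\epsilon>0$, Chen's existence theorem for approximate geodesics \cite{Chen00} provides a smooth path $(g_t)_{0\le t\le1}$ from $0$ to $f$ such that $\Delta_Sg_t<\kappa$ and
\[
 (\kappa-\Delta_Sg_t)\,\ddot g_t+|\nabla_S\dot g_t|^2=-\epsilon .
\]
Proposition~\ref{prop:dbar} gives
\[
 \frac{\D^2}{\D t^2}\Lambda(g_t)=\Var_{g_t}\Bigl(\sum_i\dot g_t(x_i)\Bigr)+\E_{g_t}\sum_i\ddot g_t(x_i)\le0 .
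\]
As the intensity of $\PP$ is one, $\Lambda(f)\le\int_S\dot g_0$. On the other hand, $t\mapsto\mathcal E(g_t)$ has second derivative $-\epsilon N$ and initial derivative $\kappa\int_S\dot g_0$. Thus $\kappa\Lambda(f)\le\mathcal E(f)+\epsilon N/2$, and we let $\epsilon\downarrow0$.

For general $f$ and $j\ge1$, let $g$ be the smooth solution of $\kappa-\Delta_Sg=\kappa e^{j(f-g)}$. It exists because the constants $\min f$ and $\max f$ are a subsolution and a supersolution. It minimizes the convex functional $\mathcal E(g)+\frac\kappa j\int_Se^{j(f-g)}$, so $\mathcal E(g)\le\mathcal E(f)+\kappa N/j$. At a maximum of $f-g$ we have $\kappa e^{j(f-g)}\le\kappa-\Delta_Sf$. Hence $f\le g+C_f/j$, with $C_f$ independent of $j$. The first case applies to $g$ and yields
\[
 \kappa\Lambda(f)\le\kappa\Lambda(g)+\kappa NC_f/j\le\mathcal E(f)+\kappa N(1+C_f)/j .
\]
Let $j\to\infty$.
\end{proof}

\section{The local envelope and the anisotropy}\label{sec:envelope}

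Fix a smooth radial function $\chi:\R^3\to[0,1]$ that equals one on $\{|u|\le2\}$ and vanishes for $|u|\ge3$. For $z\in\R^3$, define the smoothed field, the smoothed charge, and their joint size by
\begin{equation}
 e(z):=\nu\bigl(\nabla\ell_1(z-\cdot)\bigr)\in\R^3,\qquad q(z):=\nu\bigl(\chi(z-\cdot)\bigr),\qquad\xi(z)^2:=1+|e(z)|^2+q(z)^2 .
\end{equation}
The envelope at $a\in S$ is
\begin{equation}
 Y_a:=\max_{z\in S}\frac{\xi(z)^2}{\log(2+|z-a|)}\ge1 .
\end{equation}
It is a maximum of a compact family of smooth functions of the configuration. It is therefore Lipschitz and has a right derivative along every flow line.

\subsection{Deterministic transport estimates}

In this subsection fix $a,b\in S$, possibly equal, and write
\[
 d(x):=L+\min\{|x-a|,|x-b|\},\qquad Y:=Y_a+Y_b .
\]
The function $d$ is $1$-Lipschitz on $\R^3$, and the area of $S\cap\{d\le s\}$ is at most $2\pi s^2$.

\begin{lemma}[Weighted integrals]\label{lem:integrals}
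For each fixed $\alpha>2$, we have $\int_Sd^{-\alpha}\lesssim L^{2-\alpha}$. If $(\alpha,\gamma)$ is $(\frac74,1)$ or $(\frac34,2)$, then
\begin{equation}\label{eq:conv}
 \int_Sd(x)^{-\alpha}(1+|x-y|)^{-\gamma}\D x\lesssim d(y)^{-1/2}\qquad(y\in S).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from the area bound. Where $|x-y|\le d(y)/2$, the values $d(x)$ and $d(y)$ are comparable, and this region contributes $O(d(y)^{-3/4}\log d(y))$ to \eqref{eq:conv}. Elsewhere $|x-y|\gtrsim\max\{d(x),d(y)\}$, and the area bound gives $O(d(y)^{-3/4})$.
\end{proof}

Call a positive function \emph{slowly varying} if its values at points within distance $2$ of each other are comparable. Let
\[
 \mu:=\sum_i\delta_{x_i}+(1+|\nabla_SX|)\D x .
\]
This measure dominates both $|\nu|$ and the measure $|\nabla_SX|\D x$ appearing in \eqref{eq:field}.

\begin{lemma}[Control by the envelope]\label{lem:control}
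For $z\in S$,
\begin{equation}\label{eq:mass}
 \xi(z)+\mu(B(z,1))\lesssim Y^{1/2}d(z)^{1/4}.
\end{equation}
Consequently, for slowly varying $w$,
\begin{equation}\label{eq:slow}
 \int_Sw\D\mu\lesssim Y^{1/2}\int_Sw\,d^{1/4}\D x .
\end{equation}
If $|\nabla^jg(x)|\lesssim d(x)^{-1-j}$ and $|\nabla^j\varphi(u)|\lesssim(1+|u|)^{-1-j}$ for $j=0,1$, then
\begin{equation}\label{eq:linear}
 \bigl|\nu\bigl(g\,\varphi(\cdot-y)\bigr)\bigr|\lesssim Y^{1/2}d(y)^{-1/2}\qquad(y\in S).
\end{equation}
\end{lemma}

\begin{proof}
By definition, $\xi(z)^2\le Y\log d(z)$. The number of particles in $B(z,2)$ is at most $q(z)+9\pi$. For $x\in S$, the background contributes neither to $\nabla_SX(x)$ nor to the tangential part of $e(x)$, by rotation invariance. Thus
\[
 |\nabla_SX(x)|\le|e(x)|+\sum_{|x_i-x|\le1}|x-x_i|^{-1}.
\]
Integration over $B(z,1)$ proves \eqref{eq:mass}, and a covering by unit caps gives \eqref{eq:slow}. For \eqref{eq:linear}, the gradient of the test function is bounded by a multiple of
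\[
 d(x)^{-2}(1+|x-y|)^{-1}+d(x)^{-1}(1+|x-y|)^{-2}.
\]
Apply \eqref{eq:field}, \eqref{eq:slow}, and \eqref{eq:conv}.
\end{proof}

\begin{proposition}[Transport estimates]\label{prop:transport}
There is $C_0=C_0(\beta)$ such that, with $\eta:=C_0L^{-1/4}$, every collision-free configuration satisfies
\begin{equation}\label{eq:transport}
 |D_aZ_b-\langle f_a,f_b\rangle|+|D_aA_b|+|D_aY_b|\le\eta\,(Y_a+Y_b).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:v}, the $j$th derivatives of $v_a$ and $v_b$ are $O(d^{-1-j})$. We use $Y^{1/2}\le Y$ without comment.

\emph{Step 1: the linear statistic.} We have $D_aZ_b-\langle f_a,f_b\rangle=\nu(v_a\cdot\nabla_Sf_b)$. The test function has gradient $O(d^{-3})$. By \eqref{eq:field} and \eqref{eq:slow}, this term is $O(YL^{-3/4})$.

\emph{Step 2: the envelope.} For $z\in S$, separating the background and integrating by parts gives
\[
 D_ae(z)=-\nu\bigl(\nabla^2\ell_1(z-\cdot)v_a\bigr)-\int_S\nabla\ell_1(z-x)\,\dv v_a(x)\D x .
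\]
By \eqref{eq:linear} and \eqref{eq:conv}, this is $O(Y^{1/2}d(z)^{-1/2})$. Also, $|D_aq(z)|\lesssim d(z)^{-1}\mu(B(z,3))$ obeys the same bound. Together with \eqref{eq:mass}, these estimates give
\[
 |D_a(\xi(z)^2)|\lesssim Yd(z)^{-1/4}\le YL^{-1/4}
\]
uniformly in $z$. Hence $|D_aY_b|\lesssim YL^{-1/4}$.

\emph{Step 3: the first and third terms of \eqref{eq:DA}.} The first is bounded by a multiple of $\int d^{-4}\D\mu\lesssim YL^{-7/4}$. For the third, write
\[
 K_b(x,y)=(v_b(x)-v_b(y))\cdot\nabla\ell_1(x-y)+K^0(x,y).
\]
The remainder $K^0$ vanishes for $|x-y|\ge1$ and is $O(d(y)^{-2})$. Since $\nabla\ell_1$ is odd,
\[
 \nu(K_b(\cdot,y))=\nu\bigl(v_b\cdot\nabla\ell_1(\cdot-y)\bigr)+v_b(y)\cdot e(y)+\nu(K^0(\cdot,y)).
\]
Lemma~\ref{lem:control} bounds this by $O(Y^{1/2}d(y)^{-1/2})$. Multiplying by $\dv v_a=O(d^{-2})$ and integrating gives $O(YL^{-1/2})$.

\emph{Step 4: the quadratic term of \eqref{eq:DA}.} Put $u=x-y$, $t=|u|$, and $d_*=\min\{d(x),d(y)\}$. For a vector field $g$, write $[g]:=g(x)-g(y)$. Let $p:=(v_a\cdot\nabla)v_b$, so that $|p|\lesssim d^{-3}$ and $|\nabla p|\lesssim d^{-4}$. Direct differentiation gives
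\[
 K'=[p]\cdot\nabla\log|u|+\nabla^2\log|u|\bigl([v_a],[v_b]\bigr).
\]
Using the mean value theorem when $t<d_*/2$, and the size bound otherwise, we obtain
\begin{equation}\label{eq:differences}
 |[v_a]|+|[v_b]|\lesssim\min\{t\,d_*^{-2},d_*^{-1}\},\qquad|[p]|\lesssim t\,d_*^{-4}.
\end{equation}
Decompose $K'=K_0'+K_1'+K_2'$, where
\[
 K_1':=[p]\cdot\nabla\ell_1(u),\qquad K_2':=\nabla^2\ell_1(u)\bigl([v_a],[v_b]\bigr).
\]

The kernel $K_0'$ vanishes for $t\ge1$ and is $O(d_*^{-4})$ by \eqref{eq:differences}. By \eqref{eq:mass} and \eqref{eq:slow}, it contributes $O(YL^{-3/2})$.

The kernels $K_1'$ and $K_2'$ are smooth and vanish on the diagonal, so the restriction $x\ne y$ may be dropped. By oddness of $\nabla\ell_1$,
\[
 \iint K_1'\D\nu\D\nu=2\int p\cdot e\D\nu=O\Bigl(Y\int_Sd^{-5/2}\Bigr)=O(YL^{-1/2}).
\]

For $K_2'$, the product rule, \eqref{eq:ell}, and \eqref{eq:differences} give
\[
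 |\nabla_x\nabla_yK_2'|\lesssim\frac1{d_*^3(1+t)^3}+\frac1{d(x)^2d(y)^2(1+t)^2}\lesssim\frac1{d_*^3(1+t)^3}+\frac1{d(x)^3d(y)^3}.
\]
The second inequality is checked separately according to whether $1+t\le\max\{d(x),d(y)\}$. The last majorant is slowly varying in each variable. Apply \eqref{eq:field} and \eqref{eq:slow} in both variables, and use $d(x)d(y)\le d_*^2(1+t)$. This yields
\[
 \Bigl|\iint K_2'\D\nu\D\nu\Bigr|\lesssim Y\iint\frac{\D x\D y}{d_*^{5/2}(1+t)^{11/4}}+Y\Bigl(\int_Sd^{-11/4}\Bigr)^2\lesssim YL^{-1/2}.
\]
Summing the four steps proves \eqref{eq:transport}.
\end{proof}

The estimates in Steps 3 and 4 also show that $D_aA_b$ is bounded for fixed $N$. Hence Proposition~\ref{prop:ward} applies to every smooth function of finitely many of the variables $Z_b$, $A_b$, and $Y_b$.

\subsection{Exponential moments}

Write $\sigma_a^2:=\langle f_a,f_a\rangle$. This quantity is of order $\log(r/L)$, so its coefficient in the next estimate must be exact.

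\begin{proposition}[The envelope under a tilt]\label{prop:envelope}
There is $\varepsilon_0=\varepsilon_0(\beta)\in(0,1]$ such that, for every $\theta\in\R$ and $a\in S$,
\begin{equation}\label{eq:envelope}
 \E e^{\theta Z_a+\varepsilon_0Y_a}\le C(\beta,\theta)\,e^{\theta^2\sigma_a^2/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be a maximal $1$-separated subset of $S$, and put $\xi_z:=\max_{B(z,1)}\xi$ for $z\in\mathcal Z$. The embedding $H^2\subset L^\infty$, on the ball of radius $2$ about $z$ in $\R^3$, gives
\[
 \xi_z^2\lesssim1+\int\nu(\varphi)^2\D\pi_z(\varphi).
\]
Here $\pi_z$ is a fixed probability measure on the test functions $\partial^\alpha\ell_1(y-\cdot)$, with $1\le|\alpha|\le3$, and $\partial^\alpha\chi(y-\cdot)$, with $|\alpha|\le2$, where $|y-z|\le2$. Each of them satisfies $|\nabla\varphi(x)|\lesssim(1+|x-z|)^{-2}$. Hence $\langle\varphi,\varphi\rangle\lesssim1$, and $|\langle f_a,\varphi\rangle|\lesssim1$ by \eqref{eq:conv}.

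Let $\zeta$ be an independent standard normal variable. If $\epsilon\langle\varphi,\varphi\rangle\le1/4$, Proposition~\ref{prop:domination} gives
\begin{align*}
 \E e^{\theta Z_a+\epsilon\nu(\varphi)^2}&=\E\,e^{\nu(\theta f_a+\sqrt{2\epsilon}\,\zeta\varphi)}\\
 &\le e^{\theta^2\sigma_a^2/2}\,\E\,e^{\sqrt{2\epsilon}\,\theta\zeta\langle f_a,\varphi\rangle+\zeta^2/4}\le C(\beta,\theta)\,e^{\theta^2\sigma_a^2/2}.
\end{align*}
By Jensen's inequality for $\pi_z$, there is $c=c(\beta)\in(0,1]$ such that
\begin{equation}\label{eq:onesite}
 \E e^{\theta Z_a+c\xi_z^2}\le C(\beta,\theta)\,e^{\theta^2\sigma_a^2/2}\qquad(z\in\mathcal Z).
\end{equation}

Set $\omega_z:=\frac12\log(2+|z-a|)\ge\frac13$. Then $Y_a\le\max_{z\in\mathcal Z}\xi_z^2/\omega_z$. If $s:=\xi_z^2/\omega_z\ge12/c$, then
\[
 c\xi_z^2-6\omega_z=(cs-6)\omega_z\ge cs/6 .
\]
It follows that
\[
 e^{cY_a/6}\le e^2+\sum_{z\in\mathcal Z}(2+|z-a|)^{-3}e^{c\xi_z^2}.
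\]
The sum of the weights is bounded independently of $N$. Now \eqref{eq:onesite} and \eqref{eq:domination} give \eqref{eq:envelope} with $\varepsilon_0=c/6$.
\end{proof}

Given $\lambda>0$, choose $L_0=L_0(\beta,\lambda)\ge4$ so that
\begin{equation}\label{eq:L0}
 6\lambda(\lambda+1)\eta\le\varepsilon_0/\pi\qquad\text{for all }L\ge L_0 .
\end{equation}

\begin{proposition}[The anisotropy is of order one]\label{prop:anisotropy}
If $L\ge L_0$, then for every $a\in S$ and both signs,
\begin{equation}\label{eq:anisotropy}
 \E e^{\pm\lambda A_a+\varepsilon_0Y_a/2}\le C(\beta,\lambda).
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta=\pm\lambda$. For $0\le s\le1$, set
\[
 T_s:=\theta(sW_a-Z_a)+\varepsilon_0(1-s/2)Y_a=\theta(s-1)Z_a+\theta sA_a+\varepsilon_0(1-s/2)Y_a .
\]
By Proposition~\ref{prop:ward},
\[
 \frac{\D}{\D s}\E e^{T_s}=\E\bigl[(\theta W_a-\varepsilon_0Y_a/2)e^{T_s}\bigr]=\E\bigl[(\theta D_aT_s-\varepsilon_0Y_a/2)e^{T_s}\bigr].
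\]
Proposition~\ref{prop:transport} with $b=a$, together with \eqref{eq:L0}, gives
\[
 \theta D_aT_s\le\lambda^2(s-1)\sigma_a^2+2\lambda(\lambda+1)\eta Y_a\le\lambda^2(s-1)\sigma_a^2+\varepsilon_0Y_a/2 .
\]
Integrating in $s$, we find $\E e^{T_1}\le e^{-\lambda^2\sigma_a^2/2}\,\E e^{T_0}$. Since $T_0=-\theta Z_a+\varepsilon_0Y_a$, the factor $e^{-\lambda^2\sigma_a^2/2}$ exactly cancels the growth in \eqref{eq:envelope}.
\end{proof}

\section{Gaussian comparison}\label{sec:interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Take $L_0$ as in \eqref{eq:L0}, and take $\Gamma$ independent of the particles. Fix a sign $\pm$. For $0\le\tau\le\pi/2$ and $a\in\cA$, define
\begin{equation}
 U_a(\tau):=\lambda\bigl(W_a\sin\tau+\Gamma_a\cos\tau-A_a\bigr)\pm\varepsilon(\tau)Y_a,\qquad\varepsilon(\tau):=\varepsilon_0\Bigl(\frac12-\frac\tau\pi\Bigr).
\end{equation}
Thus $U_a(\pi/2)=\lambda Z_a$ and $U_a(0)=\lambda\Gamma_a-\lambda A_a\pm\varepsilon_0Y_a/2$. For a vector $U\in\R^\cA$, put
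\[
 F(U):=\log\sum_ae^{U_a},\qquad p_a:=e^{U_a-F(U)},\qquad H(U):=\psi(F(U)),
\]
where $\psi(x):=\log(1+e^{\pm(x-c)})$. We have $\pm\psi'=|\psi'|\le1$ and $|\psi''|\le|\psi'|$. Evaluating the derivatives of $\psi$ at $F(U)$,
\[
 \partial_aH=\psi'p_a,\qquad\partial_a\partial_bH=\psi''p_ap_b+\psi'(p_a\delta_{ab}-p_ap_b).
\]
In particular,
\begin{equation}\label{eq:hessian}
 \sum_b|\partial_a\partial_bH|\le3|\psi'|p_a .
\end{equation}

Differentiation gives
\begin{equation}\label{eq:derivative}
 \frac{\D}{\D\tau}\E H(U(\tau))=\lambda\sum_a\E\bigl[(W_a\cos\tau-\Gamma_a\sin\tau)\partial_aH\bigr]-\frac{\varepsilon_0}\pi\E\Bigl[|\psi'|\sum_ap_aY_a\Bigr].
\end{equation}
The Ward identity, applied with $\Gamma$ fixed, and Gaussian integration by parts give, respectively,
\[
 \E[W_a\partial_aH]=\sum_b\E[\partial_a\partial_bH\,D_aU_b],\qquad\E[\Gamma_a\partial_aH]=\lambda\cos\tau\sum_b\langle f_a,f_b\rangle\E[\partial_a\partial_bH].
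\]
The first term on the right of \eqref{eq:derivative} therefore equals
\begin{equation}\label{eq:error}
 \lambda\cos\tau\sum_{a,b}\E\Bigl[\partial_a\partial_bH\,\bigl(D_aU_b-\lambda\langle f_a,f_b\rangle\sin\tau\bigr)\Bigr].
\end{equation}
Since $U_b=\lambda Z_b\sin\tau-\lambda(1-\sin\tau)A_b\pm\varepsilon(\tau)Y_b+\lambda\Gamma_b\cos\tau$, Proposition~\ref{prop:transport} yields
\[
 \bigl|D_aU_b-\lambda\langle f_a,f_b\rangle\sin\tau\bigr|\le(\lambda+1)\eta(Y_a+Y_b).
\]
By \eqref{eq:hessian} and symmetry in $(a,b)$, \eqref{eq:error} is at most $6\lambda(\lambda+1)\eta\,\E[|\psi'|\sum_ap_aY_a]$. Condition \eqref{eq:L0} now shows that \eqref{eq:derivative} is nonpositive. Hence
\begin{equation}\label{eq:monotone}
 \E\psi(F(\lambda Z))\le\E\psi(F(U(0))).
\end{equation}

It remains to remove the perturbation at $\tau=0$. The weights $p_a^\Gamma:=e^{\lambda\Gamma_a-F(\lambda\Gamma)}$ are independent of the particles, and
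\[
 F(U(0))-F(\lambda\Gamma)=\log\sum_ap_a^\Gamma e^{-\lambda A_a\pm\varepsilon_0Y_a/2}.
\]
For the sign $+$, use $\log x\le x$. For the sign $-$, use Jensen's inequality and then $x\le e^x$. In both cases,
\[
 \pm\bigl(F(U(0))-F(\lambda\Gamma)\bigr)\le\sum_ap_a^\Gamma e^{\mp\lambda A_a+\varepsilon_0Y_a/2}.
\]
The right side is nonnegative, and its expectation is at most $C(\beta,\lambda)$ by Proposition~\ref{prop:anisotropy}. The function $\psi$ is monotone and $1$-Lipschitz, and it differs from $(\pm(x-c))_+$ by at most $\log2$. So \eqref{eq:monotone} gives
\[
 \E\bigl(\pm(F(\lambda Z)-c)\bigr)_+\le\E\bigl(\pm(F(\lambda\Gamma)-c)\bigr)_++C .
\]
Add the inequalities for the two signs.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{The Gaussian input}

Let $V_n:=\{0,\dots,n-1\}^2$, and let $(\phi_v)_{v\in V_n}$ be a centered Gaussian field such that
\begin{equation}\label{eq:logcorr}
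 \Bigl|\Cov(\phi_u,\phi_v)-\log\frac n{1+|u-v|}\Bigr|\le\alpha\qquad(u,v\in V_n).
\end{equation}
Put $m_n:=2\log n-\frac34\log\log n=\m(n^2)+O(1)$. Condition \eqref{eq:logcorr} implies assumptions (A.0) and (A.1) of Ding, Roy, and Zeitouni. Their results \cite[Prop.~1.1 and Thm.~1.2]{DRZ17} state that, for large $n$ and with $C$ depending only on $\alpha$,
\begin{gather}
 \bigl|\E\max_{V_n}\phi-m_n\bigr|\le C,\label{eq:DRZmean}\\
 \PP\bigl(\max_B\phi\ge m_n+z-y\bigr)\le C\Bigl(\frac{|B|}{n^2}\Bigr)^{1/2}z\,e^{-2(z-y)}\qquad(B\subset V_n,\ z\ge1,\ y\ge0).\label{eq:DRZtail}
\end{gather}

\begin{lemma}[Gaussian free energy]\label{lem:gaussian}
Under \eqref{eq:logcorr}, for every $\gamma>4$ and all large $n$,
\[
 \E\Bigl|\log\sum_ve^{\gamma\phi_v}-\gamma m_n\Bigr|\le C(\alpha,\gamma).
\]
\end{lemma}

\begin{proof}
Write $F:=\log\sum_ve^{\gamma\phi_v}$. Since $F\ge\gamma\max\phi$, \eqref{eq:DRZmean} gives $\E F\ge\gamma m_n-C$. It therefore suffices to bound $\E(F-\gamma m_n)_+$.

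Let $(g_v)$ be independent standard Gumbel variables, independent of $\phi$. Given $\phi$, the variable $\max_v(\gamma\phi_v+g_v)-F$ is again standard Gumbel, and so has positive mean. By Jensen's inequality,
\[
 \E(F-\gamma m_n)_+\le\gamma\,\E\bigl(\max_v(\phi_v+g_v/\gamma)-m_n\bigr)_+ .
\]
Let $B_0:=\{v:g_v<1\}$ and $B_j:=\{v:j\le g_v<j+1\}$ for $j\ge1$. Then $\E|B_j|\le n^2e^{-j}$. Conditioning on $g$ and applying \eqref{eq:DRZtail} with $y=(j+1)/\gamma$, we obtain, for $z\ge1$,
\[
 \PP\bigl(\max_v(\phi_v+g_v/\gamma)\ge m_n+z\bigr)\le Cze^{-2z}\sum_{j\ge0}e^{-j/2+2(j+1)/\gamma}.
\]
The series converges because $\gamma>4$. Integrate in $z$.
\end{proof}

\subsection{The maximum over a cap}

\begin{proposition}[Local maximum]\label{prop:local}
There are $r_0$ and $C$, depending only on $\beta$, such that, for every $N$, every $o\in S$, and $r_0\le r\le R/10$,
\begin{equation}\label{eq:local}
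 \E\Bigl|\max_{B(o,r)}(X-X_r)-\frac{\m(r^2)}{\sqrt\beta}\Bigr|\le C .
\end{equation}
Moreover, the oscillation $O_r$ of $X_r$ on $B(o,2r)$ satisfies $\E O_r\le C$.
\end{proposition}

\begin{proof}
The formula for $X_r$ defines a smooth function on $\R^3$. Proposition~\ref{prop:domination} implies $\E\nu(g)^2\le\langle g,g\rangle$. With \eqref{eq:ell}, this gives $\E|\nabla^jX_r(z)|^2\lesssim r^{-2j}$ for $1\le j\le3$ and $|z-o|\le3r$. The Sobolev embedding at scale $r$ yields $\E O_r\lesssim1$.

Set $\lambda_1=5\sqrt\beta$ and $\lambda_2=10\sqrt\beta$. Fix $L=L(\beta)$ for which Theorem~\ref{thm:comparison} applies to both values, and take $r_0\ge2L$ large. Write $m:=\beta^{-1/2}\m(r^2)$.

\emph{Step 1: grids.} Identify the tangent plane at $o$ with $\R^2$. Let $\iota:\{|y|\le5r\}\to S$ be the local inverse of the orthogonal projection onto that plane. It multiplies distances and areas by factors between $1$ and $2$. Consider the grids
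\[
 \cA_y:=\iota\bigl(y+\mathbb Z^2\cap[-n_1,n_1]^2\bigr)\quad(y\in[0,1)^2),\qquad\cA':=\iota\bigl(\mathbb Z^2\cap[-n_2,n_2]^2\bigr),
\]
where $n_1=\lceil2r\rceil$ and $n_2=\lfloor r/8\rfloor$. The grids $\cA_y$ together cover $B(o,2r)$, and $\cA'\subset B(o,r/2)$.

Let $\cA$ be any one of these grids. By \eqref{eq:cov}, the field $\sqrt\beta\,\Gamma$ on $\cA$ satisfies \eqref{eq:logcorr}, with $n$ comparable to $r$ and with $\alpha$ depending only on $\beta$. Put $F_k:=\log\sum_{a\in\cA}e^{\lambda_kZ_a}$. Theorem~\ref{thm:comparison} and Lemma~\ref{lem:gaussian} give $\E|F_k-\lambda_km|\lesssim1$ for $k=1,2$. The maximum is bracketed by these two free energies:
\[
 \frac{F_2-F_1}{\lambda_2-\lambda_1}\le\max_\cA Z\le\frac{F_1}{\lambda_1}.
\]
We conclude that
\begin{equation}\label{eq:grid}
 \E\bigl|\max_\cA Z-m\bigr|\lesssim1 .
\end{equation}

\emph{Step 2: the lower bound.} For $a\in\cA'$, \eqref{eq:smoothing} gives $X_L(a)\le\max_{B(a,L)}X$, and $B(a,L)\subset B(o,r)$. Hence
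\[
 \max_{\cA'}Z\le\max_{B(o,r)}(X-X_r)+O_r .
\]

\emph{Step 3: the upper bound.} Let $z\in B(o,r)$. Applying \eqref{eq:smoothing} at scale $1$ and then at scale $L$,
\[
 X(z)\le\int_Sk_1(z,a)X(a)\D a+O(1)\le\int_Sk_1(z,a)X_L(a)\D a+O(1).
\]
The kernel $k_1$ is bounded, and each grid has $O(1)$ points in $B(z,1)$. Therefore
\begin{align*}
 X(z)-X_r(z)-m&\le O(1)+O_r+\int_Sk_1(z,a)(Z_a-m)_+\D a\\
 &\lesssim1+O_r+\int_{[0,1)^2}\bigl(\max_{\cA_y}Z-m\bigr)_+\D y .
\end{align*}
The last bound does not depend on $z$. Taking expectations in Steps 2 and 3 and using \eqref{eq:grid} proves \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $c\le1/10$ such that $U$ contains a closed cap of radius $c$, and set $r=cR$. Then $\m(r^2)-\m(N)$ is bounded. Cover $S$ by a number of caps $B(o_j,r)$ that depends only on $c$, with $B(o_1,r)\subset RU$.

The function $X_r$ has mean zero on $S$. Thus $\max_S|X_r|$ is at most the sum of its oscillations on the caps $B(o_j,2r)$, and it has bounded expectation. Finally,
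\[
 \max_{B(o_1,r)}(X-X_r)-\max_S|X_r|\le\sup_{RU}X\le\max_j\max_{B(o_j,r)}(X-X_r)+\max_S|X_r| .
\]
Apply Proposition~\ref{prop:local}.
\end{proof}

\subsection{The Ginibre ensemble}

\begin{proof}[Proof of Theorem~\ref{thm:ginibre}]
In the plane, let $g_s:=\log|\cdot|-\ell_s$. This function is supported in $\{|u|\le s\}$ and depends only on $|u|/s$.

\emph{Step 1: the infinite process.} For a locally finite configuration $(\zeta_i)$ in $\C$, define
\[
 M_r(o):=\max_{|a-o|\le r}\Bigl(\sum_ig_r(a-\zeta_i)-\int_\C g_r\Bigr).
\]
The function $e^{g_r}$ is continuous and equals one outside a disk. Hence $M_r(o)$ is a continuous functional of the configuration.

For $\beta=2$, the gas \eqref{eq:law} is determinantal \cite{Kri09}. In the stereographic coordinate $\zeta$ that is isometric at a base point, its kernel with respect to Lebesgue measure is
\[
 \frac{(1+\pi\zeta\bar\zeta'/N)^{N-1}}{(1+\pi|\zeta|^2/N)^{(N+1)/2}(1+\pi|\zeta'|^2/N)^{(N+1)/2}} .
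\]
This converges locally uniformly to the kernel of the infinite Ginibre process of intensity one. Chordal distances converge locally uniformly to Euclidean distances, and $g_r$ has the same integral on $S$ as on $\C$. Letting $N\to\infty$ in \eqref{eq:local}, with $r$ fixed, and using Fatou's lemma, we obtain
\begin{equation}\label{eq:infinite}
 \E\bigl|M_r(o)-\m(r^2)/\sqrt2\bigr|\le C\qquad(r\ge r_0)
\end{equation}
for the infinite Ginibre process. By stationarity this holds for every $o\in\C$.

\emph{Step 2: the local part of $\Psi_N$.} Choose $c>0$ such that $\mathcal K$ contains a closed disk of radius $c$ and the $3c$-neighborhood of $\mathcal K$ lies in $\{|z|\le\rho\}$ for some $\rho<1$. Cover $\mathcal K$ by finitely many closed disks $\mathcal D_j$ of radius $c$ centered in $\mathcal K$, with $\mathcal D_1\subset\mathcal K$. Let $z_1,\dots,z_N$ be the eigenvalues of $G_N$. Since $\frac1\pi\int_{|w|<1}\log|z-w|\D w=\frac12(|z|^2-1)$ for $|z|\le1$, on these disks $\Psi_N=\Psi^{\rm loc}+\Psi^{\rm sm}$, where
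\begin{align*}
 \Psi^{\rm loc}(z)&:=\sum_ig_c(z-z_i)-\frac N\pi\int_\C g_c,\\
 \Psi^{\rm sm}(z)&:=\sum_i\ell_c(z-z_i)-\frac N\pi\int_{|w|<1}\ell_c(z-w)\D w .
\end{align*}

The points $\sqrt{N/\pi}\,z_i$ form a determinantal process whose kernel is a subprojection of the infinite Ginibre kernel. For nested projections, the two processes can be coupled so that the smaller is a subset of the larger \cite{Gol10}. The intensity of the eigenvalues is
\[
 \varrho_N(z)=\frac N\pi e^{-N|z|^2}\sum_{k<N}\frac{(N|z|^2)^k}{k!},
\]
which differs from $N/\pi$ by an exponentially small amount on $\{|z|\le\rho\}$. So the coupled processes agree on the corresponding dilated disk with probability tending to one. By \eqref{eq:infinite} with $r=c\sqrt{N/\pi}$, the sequence $\max_{\mathcal D_j}\Psi^{\rm loc}-\m(N)/\sqrt2$ is tight for each $j$.

\emph{Step 3: the smooth part.} The symmetric Ginibre Poincar\'e inequality \cite{Cha26,Suz26}, \cite[\S4.1]{Ros26} gives $\Var(\sum_i\varphi(z_i))\le\frac12\|\nabla\varphi\|_\infty^2$. Apply it to $\ell_c(z-\cdot)$ and its derivatives up to order two. The Sobolev embedding then shows that $\E\max_{\mathcal D_j}|\Psi^{\rm sm}-\E\Psi^{\rm sm}|$ is bounded in $N$.

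By Newton's theorem, $\E\Psi^{\rm sm}$ is an average of $\E\Psi_N$ over a disk of radius $c$. The function $\E\Psi_N$ is radial. Its Laplacian is $2\pi(\varrho_N-N/\pi)$, which tends to zero uniformly on $\{|z|\le\rho\}$. Integrating $\log|z|$ against $\varrho_N$ gives
\[
 \E\Psi_N(0)=\frac N2\Bigl(\frac{\Gamma'(N+1)}{\Gamma(N+1)}-\log N\Bigr)\longrightarrow\frac14,
\]
where $\Gamma$ here is Euler's function. Thus $\E\Psi^{\rm sm}$ is bounded on the disks, and $\max_{\mathcal D_j}|\Psi^{\rm sm}|$ is tight.

The theorem follows from Steps 2 and 3, since $\max_{\mathcal D_1}\Psi_N\le\max_{\mathcal K}\Psi_N\le\max_j\max_{\mathcal D_j}\Psi_N$.
\end{proof}

\section{Perspective and outlook}\label{sec:outlook}

\subsection{Where the temperature restriction enters}

The sign of $1-\beta/2$ in Proposition~\ref{prop:dbar} is the only essential use of $\beta\le2$. The Ward identity and the transport estimates hold for every $\beta>0$. The interpolation needs only the bound \eqref{eq:envelope}, and the passage to the maximum also uses the variance bounds for $X_r$. Proving these two inputs for some $\beta>2$ would extend Theorem~\ref{thm:main} to that value. A sub-Gaussian bound with a larger constant would not be enough for this argument: Proposition~\ref{prop:anisotropy} would then lose a power of $N$.

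\subsection{Convergence in law}

One expects the recentered maximum to converge to a randomly shifted Gumbel law. The shift should contain a constant determined by the arrangement of the particles near an extremal point. Our argument discards this information when it replaces $X$ by $X_L$, at a cost of $O(L^2)$. Recovering it would require a description of the microscopic process under a large logarithmic tilt, for which the screening methods of \cite{BL26} are a natural starting point.

\end{document}
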